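\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\epsilon}
\newcommand{\cs}{\mathfrak c}
\newcommand{\ie}{\mathfrak e}
\newcommand{\en}{\mathfrak h}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Bohm criterion and Child--Langmuir law]{The Bohm Criterion and the Child--Langmuir Law as a Singular Limit of the Ion Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A plasma slab, initially at rest, faces an absorbing electrode whose voltage is of order $\e^{-4/3}$, where $\e$ is the Debye length. We prove that, as $\e\to0$, weak solutions of the planar Navier--Stokes--Poisson, Euler--Poisson and Vlasov--Poisson systems for ions converge to a quasi-neutral rarefaction wave with a free boundary. Ions cross this boundary at least at the ion sound speed, which is the Bohm criterion. Beyond it they form a Child--Langmuir sheath. The two regions are joined by a strong boundary layer of unbounded amplitude, whose profile is identified. The data contain no sheath and violate the Bohm criterion, and neither the wave nor the layer is small.
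\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the formation of the sheath that separates a plasma from a wall absorbing its ions. The electrons are massless and have the Maxwell--Boltzmann density $e^{-\phi}$. The motion is planar, in $0<x<\ell$. If the ions form a fluid with density $\rho$ and velocity $u$, then
\begin{equation}\label{NSP}
\left\{\begin{aligned}
&\rho_t+(\rho u)_x=0,\\
&(\rho u)_t+(\rho u^2+T^i\rho^\gamma)_x=\rho\phi_x+\nu\e^2u_{xx},\\
&\e^2\phi_{xx}+e^{-\phi}=\rho .
\end{aligned}\right.
\end{equation}
Here $\e$ is the scaled Debye length, $\gamma>1$, $T^i\ge0$ and $\nu\ge0$, with $\nu=0$ if $T^i=0$. For collisionless ions, the first two equations are replaced by
\begin{equation}\label{VP}
f_t+vf_x+\phi_xf_v=0,\qquad (\rho,\rho u)=\int_\R(1,v)f\,dv .
\end{equation}
The plane $x=0$ is a plane of symmetry. The wall $x=\ell$ absorbs every ion that reaches it, and
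\begin{equation}\label{BC}
\phi_x(t,0)=0,\qquad \phi(t,\ell)=\e^{-4/3}V(t),
\end{equation}
where $V>0$ is any $C^1$ function. This is the scaling in which the sheath has thickness of order one. At $t=0$ the ions are at rest, with unit density, in $0<x<A$, where $A<\ell$.

Formally, the plasma is quasi-neutral in the limit $\e\to0$. It obeys the Euler equations with pressure $\rho+T^i\rho^\gamma$ in a region $x<X(t)$. Plasma physics closes this description with two rules. The \emph{Bohm criterion} \cite{Bohm,Rie} is
\begin{equation}\label{Bohm}
u-X'\ge\sqrt{1+\gamma T^i\rho^{\gamma-1}}\qquad\text{at }x=X(t).
\end{equation}
The \emph{Child--Langmuir law} \cite{Child} gives the ion current across the sheath:
\begin{equation}\label{CL}
I=\frac{4\sqrt2}{9}\,\frac{V^{3/2}}{(\ell-X)^2}.
\end{equation}
Our aim is to deduce both rules, and the motion of $X$, from \eqref{NSP} or \eqref{VP}.

Strong boundary layers in the quasi-neutral limit were justified for an impermeable wall by G\'erard-Varet, Han-Kwan and Rousset \cite{GHR1}. Ju, Luo and Xu \cite{JLX} did this for a viscous plasma, with viscosity of order $\e^2$ as in \eqref{NSP}. Absorbing walls are treated in \cite{GHR2,JKS}. The sheath theorem of \cite{GHR2} assumes a strict Bohm inequality and a layer of small amplitude. In \cite{GHR1,JLX,GHR2} the solution starts close to an approximate solution that already contains the layer. The stability theory of stationary sheaths, fluid \cite{Suz,NOS} or kinetic \cite{STZ,Bad}, also starts near a sheath. The Bohm criterion is known rigorously as a solvability condition for the stationary problem \cite{ST}, and the Child--Langmuir law as a limit of stationary problems \cite{DR}. See \cite{BG} for well-posedness of a kinetic plasma--wall problem at fixed $\e$, and \cite{DYY,WY} for quasi-neutral limits towards rarefaction waves without a wall.

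Moving sheaths have been described by formal arguments. Models combining \eqref{Bohm}, \eqref{CL} and a rarefaction wave go back to \cite{AA,AV,RD}, and we do not claim the limit model as new. Ha and Slemrod \cite{HS} and Feldman, Ha and Slemrod \cite{FHS} derived plasma--sheath interface models formally and proved existence theorems for them. Degond, Parzani and Vignal \cite{DPV} formally coupled a quasi-neutral plasma to a Child--Langmuir beam across a gap. As far as we know, convergence of the time-dependent equations to such a model has not been proved.

The difficulty is that no accurate approximate solution is available. The layer must form from discontinuous data, and it may be sonic. Its velocity gradient is of order $1/\e$, and the electric stress enters the usual relative energy inequality with the wrong sign. Moreover, the wall supplies energy of order $\e^{-4/3}$, while we need the energy of the plasma up to $o(1)$.

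We use a modulated energy, as in Brenier \cite{Bre} and Han-Kwan \cite{HK}, but we evaluate the reference state at the mass coordinate of the solution itself. The reference layer follows the solution, in the spirit of the shifts in \cite{Leg}. The ion stress then has a good sign, as in Bony's interaction functional \cite{Bony}. The electric terms become a functional of the electron density alone. The main new fact is that the sheath profile is a \emph{global} minimizer of this functional.

The result has the following limits. The geometry is planar, the limiting initial state is uniform, and the initial gap $\ell-A$ is arbitrary but positive. Bounded voltages and isothermal ions are not covered. For \eqref{VP} we show that the solutions considered exist for all time. For \eqref{NSP} the theorem applies to every solution in the sense of Definition \ref{def}, but we do not construct such solutions.

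Throughout, $c$ and $C$ are positive constants independent of $\e$, and $o(1)$ refers to $\e\to0$ unless stated otherwise. We write $a_\pm=\max(\pm a,0)$, and $|S|$ for the Lebesgue measure of $S$. We set $\delta=\e^{2/3}$.

\section{Main results}

\subsection{The limit solution and the sheath profile}
In terms of the specific volume $\tau=1/\rho$, put
\begin{gather*}
p=T^i\tau^{-\gamma},\qquad \ie=\frac{\tau p}{\gamma-1},\qquad \Pi=\frac1\tau+p,\qquad \en=-\ln\tau+\tau p+\ie,\\
\cs=\sqrt{-\Pi'},\qquad U(\tau)=\int_1^\tau\cs .
\end{gather*}
The function $\cs$ decreases from $\infty$ to $0$, and $\tau\cs(\tau)$ is the right side of \eqref{Bohm}. The sheath thickness $L$, the current $I$ and the specific volume $\tau_s$ at the sheath edge will satisfy
\begin{equation}\label{ode}
\begin{gathered}
I=\frac{4\sqrt2}{9}\frac{V^{3/2}}{L^2},\qquad L'=I\tau_s-U(\tau_s),\qquad L(0)=\ell-A,\\
\cs(\tau_s(t))=\min\Big\{\cs(1),\ \inf_{0\le t'<t}\frac1{t-t'}\int_{t'}^tI\Big\}.
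\end{gathered}
\end{equation}
The mass left in the plasma is $\sigma(t)=A-\int_0^tI$. For a mass coordinate $m<\sigma(t)$, define
\begin{equation}\label{wave}
\cs(\tau(t,m))=\min\Big\{\cs(1),\ \inf_{0\le t'<t}\frac{\sigma(t')-m}{t-t'}\Big\},\qquad u=U(\tau).
\end{equation}

\begin{prop}\label{limit}
Problem \eqref{ode} has a unique global solution with $L>0$. Denote it, and the associated functions, by $L^0,I^0,\tau^0_s,\sigma^0,\tau^0,u^0$. Suppose that
\begin{equation}\label{time}
\sigma^0(t)>\cs(1)(T-t)\qquad\text{for }0\le t\le T .
\end{equation}
Then on $[0,T]$ the pair $(\tau^0,u^0)$ solves the quasi-neutral Euler equations
\begin{equation}\label{euler}
\tau_t=u_m,\qquad u_t+\Pi(\tau)_m=0,\qquad u(t,0)=0,
\end{equation}
and $X^0:=\ell-L^0=\int_0^{\sigma^0}\tau^0dm$. Both \eqref{Bohm} and \eqref{CL} hold.
\end{prop}

Condition \eqref{time} says that no signal has reached the plane of symmetry. For given $T$, $V$ and $\ell-A$, it holds when $A$ is large. We regard $\rho^0=1/\tau^0$ and $u^0$ as functions of $x=\int_0^m\tau^0$, and set $\rho^0=0$ for $x>X^0$.

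Next let $\tau_-\ge1$ and $j\ge\cs(\tau_-)$. For $\tau>\tau_-$ put $\Lambda=j^2+p'(\tau)$ and
\begin{equation}\label{prof}
\begin{gathered}
\bar n=\frac1{\tau_-}\exp\Big(-\int_{\tau_-}^\tau\tau\Lambda\,d\tau\Big),\qquad
\bar E=\Big(2\int_{\tau_-}^\tau(1-\bar n\tau)\Lambda\,d\tau\Big)^{1/2},\\
\bar N=\int_\tau^\infty\frac{\bar n\tau\Lambda}{\bar E}\,d\tau,\qquad \bar\mu=\bar E-\bar N .
\end{gathered}
\end{equation}
Since $\Lambda\ge\tau_-^{-2}$, the product $\bar n\tau$ decreases from $1$ to $0$. Also $\bar E=O(\tau-\tau_-)$ near $\tau_-$. Hence $\bar N$ decreases from $\infty$ to $0$, and $\bar\mu$ increases from $-\infty$ to $\infty$. Define $\xi\in\R$ by $d\xi=-d\bar N/\bar n$, with $\xi=0$ at $\bar N=1$, and set
\[
\Phi(\xi;\tau_-,j)=-\ln\bar n .
\]
This is the classical steady sheath with ion flux $j$, continued to infinite amplitude. Its field is $\bar E$, its electron density is $\bar n$, and $\bar N$ is the electron mass to the right of $\xi$.

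\subsection{Main theorem}
Only the balance laws will be used. We collect them in a definition.

\begin{defn}\label{def}
An \emph{admissible solution} on $[0,T]$ consists of $0\le\rho\in L^\infty$ and $J=\rho u\in L^\infty(0,T;L^2)$, weakly continuous in time, and of the solution $\phi$ of $\eqref{NSP}_3$, \eqref{BC}. We require that there exist integrable functions $P(t,x)$, $\mathfrak d(t,x)\ge0$, $J_w(t)\ge0$, $P_w(t)$, $\Theta_w(t)\ge0$ and an absolutely continuous function $\mathcal E(t)$ such that, for $\psi\in C^1$,
\begin{align*}
\frac d{dt}\int\rho\psi\,dx&=\int(\rho\psi_t+J\psi_x)\,dx-J_w\psi(t,\ell),\\
\frac d{dt}\int J\psi\,dx&=\int(J\psi_t+P\psi_x+\rho\phi_x\psi)\,dx-P_w\psi(t,\ell)\quad\text{if }\psi(\cdot,0)=0,\\
\mathcal E'&=\int(J\phi_x-\mathfrak d)\,dx-\Theta_w,\qquad \mathcal E\ge\int\rho\big(\tfrac12u^2+\ie\big)dx,
\end{align*}
and
\begin{equation}\label{signs}
P\ge\rho u^2+p-\e\sqrt{\nu\mathfrak d},\qquad P_w^2\le2J_w\Theta_w .
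\end{equation}
\end{defn}

The last inequality expresses absorption. The definition covers three cases.

(a) Solutions of \eqref{NSP} with $\nu>0$, bounded density and the energy inequality, where the gas is stress-free at its right end and does not enter through the wall. Here $\mathfrak d=\nu\e^2u_x^2$.

(b) Bounded entropy solutions of \eqref{NSP} with $\nu=0$ whose trace at the wall is vacuum or satisfies $u\ge\sqrt{\gamma p/\rho}$.

(c) Bounded, compactly supported solutions $f\ge0$ of \eqref{VP}, with specular reflection at $x=0$ and $f(t,\ell,v)=0$ for $v<0$. Here $P=\int v^2f\,dv$ and $\mathfrak d=0$, and the wall inequality is that of Cauchy--Schwarz. One may always take $T^i=0$. If $f\le(12T^i)^{-1/2}$, one may take $T^i>0$ and $\gamma=3$.

On the initial data we assume only that
\begin{equation}\label{data}
\operatorname{supp}\rho^\e(0)\subset[0,A],\quad \int_0^A(\rho^\e\ln\rho^\e-\rho^\e+1)(0)\,dx\to0,\quad \mathcal E^\e(0)\to A\,\ie(1).
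\end{equation}
In case (c), an example is $f(0)=(2b)^{-1}\mathbf 1_{[0,A]\times[-b,b]}$, with $b\to0$ for cold ions or $b=\sqrt{3T^i}$ for warm ions.

\begin{thm}\label{main}
Assume \eqref{time}. Let $(\rho^\e,u^\e,\phi^\e)$ be admissible solutions on $[0,T]$ satisfying \eqref{data}. Then the following hold as $\e\to0$.

\textbf{(i)} (Plasma.) For every $\theta>0$, uniformly in $t\in[0,T]$,
\[
\|e^{-\phi^\e}-\rho^0\|_{L^1(0,\ell)}+\sup_x\Big|\int_0^x(\rho^\e-\rho^0)\Big|+\int_{x<X^0-\theta}\rho^\e|u^\e-u^0|^2dx\to0 .
\]

\textbf{(ii)} (Sheath.) The absorbed mass $\int_0^tJ^\e_w$ converges uniformly to $\int_0^tI^0$, and
\[
\int_0^T\sup_x\Big|\e^{4/3}\phi^\e-V\Big(\frac{(x-X^0)_+}{L^0}\Big)^{4/3}\Big|\,dt\to0 .
\]

\textbf{(iii)} (Boundary layer.) Define $X^\e(t)$ by $\int_{X^\e}^\ell e^{-\phi^\e}dx=\e$. For every $R$,
\[
|X^\e-X^0|+\sup_{|\xi|\le R}\big|\phi^\e(t,X^\e+\e\xi)-\Phi(\xi;\tau^0_s(t),I^0(t))\big|\to0
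\]
in measure on $(0,T)$.
\end{thm}

The theorem also gives the Bohm criterion with equality. Let $\tau_B>1$ solve $U(\tau_B)=\tau_B\cs(\tau_B)$, and let $I_B=\cs(\tau_B)$. For cold ions, $I_B=1/e$.

\begin{cor}
If $V$ is constant and $I^0(0)>I_B$, then $I^0(t)$ decreases to $I_B$ as $t\to\infty$. Equality holds in \eqref{Bohm} as soon as $I^0\le\cs(1)$, which happens in finite time.
\end{cor}

Indeed, replace the last line of \eqref{ode} by $\cs(\tau_s)=\min\{\cs(1),I\}$. This gives an autonomous equation whose right side is positive for $I>I_B$ and zero at $I_B$. Along its solution $I$ decreases, so that solution solves \eqref{ode}.

The proof of Theorem \ref{main} is a bootstrap argument. We locate the sheath edge by requiring that the ions beyond it carry the whole voltage. A crude modulated energy shows that the plasma has bounded energy. On the time scale $\delta$, the sheath is then a diode with a fixed gap, and a Liouville theorem shows that its current is \eqref{CL}. Finally, we build a sharp modulated energy from the limiting current. The variational inequality for the profile shows that the layer produces no relative energy.

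\section{Proof of the main theorem}

Subsections 3.1 and 3.2 concern the limit objects. Subsection 3.3 introduces the modulated energy and the a priori assumption. The next four subsections contain the estimates, after which we conclude.

\subsection{Preliminaries on simple waves and sheath profiles}

\begin{prop}\label{simple}
Let $\sigma$ be Lipschitz with $c\le I=-\sigma'\le C$. The function $\tau$ in \eqref{wave} is bounded, nondecreasing in $t$ and $m$, and locally Lipschitz in $\{m<\sigma(t)\}$. The two differential equations in \eqref{euler} hold. As $m\uparrow\sigma(t)$, $\tau$ tends to the value $\tau_s$ in \eqref{ode}, and $\cs(\tau_s)\le I$ a.e. As long as $\sigma>0$ and $\tau(t,0)=1$,
\begin{equation}\label{vol}
\frac d{dt}\int_0^\sigma\tau\,dm=U(\tau_s)-I\tau_s .
\end{equation}
\end{prop}

\begin{proof}
Only times with $t-t'\ge(\sigma(t)-m)/\cs(1)$ matter in \eqref{wave}. This gives the local Lipschitz bound. Each function $b=(\sigma(t')-m)/(t-t')$ solves $b_t=bb_m$, and so does a constant. At a point of differentiability, the minimum has the gradient of a minimizing function. Hence $\tau_t=\cs\tau_m$, which gives both equations. Monotonicity, boundedness and the trace follow from the formula. For \eqref{vol}, differentiate $\int_0^{\sigma-h}\tau\,dm$ and let $h\to0$.
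\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
The map $I\mapsto\cs(\tau_s)$ is $1$-Lipschitz on $C[0,t]$ for each $t$. Picard iteration therefore gives a unique local solution.

Work on a bounded time interval. If $I\ge\cs(1)$, then $L'\ge I\tau_s-\cs(1)(\tau_s-1)>0$. Thus $L$ is bounded below. At a time when $L$ equals its running maximum, $\cs(\tau_s)\ge cL^{-2}$. Then $\tau_s\le\cs(1)/\cs(\tau_s)\le CL^2$ and $L'\le C$. So the solution is global.

By \eqref{time}, $\tau^0(t,0)=1$, and Proposition \ref{simple} applies. At the edge, $u^0-(X^0)'=I^0\tau^0_s\ge\cs(\tau^0_s)\tau^0_s$, which is \eqref{Bohm}.
\end{proof}

Now let $j>\cs(\tau_-)$, and parametrize \eqref{prof} by $\mu=\bar\mu\in\R$, writing $\tau=\bar\tau(\mu)$. Then
\[
\Lambda(\bar\tau)\bar\tau'=\bar E,\qquad \bar E'=1-\bar n\bar\tau,\qquad d\bar n/d\bar N=\bar E=\mu+\bar N .
\]
We set
\[
F=j^2\bar\tau',\qquad g=\bar E-\mu_+>0,\qquad G=F-\mu_+=g-p(\bar\tau)',\qquad \varpi=\int_\mu^\infty G .
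\]

\begin{prop}\label{profile}
The functions $\bar E$ and $\bar\tau$ are increasing and convex. The functions $G,F'$ are bounded, and $\int(1+\mu^2)G<\infty$. For some $\lambda>0$, as $\mu\to-\infty$, $\bar E\ge ce^{\lambda\mu}$ and $\bar E,\bar E',F,F'=O(e^{\lambda\mu})$. Moreover,
\begin{equation}\label{first}
\varpi(-\infty)=\Pi(\tau_-),\qquad j^2(\bar\tau-\tau_-)=\Pi(\tau_-)-\varpi+\tfrac12\mu_+^2 .
\end{equation}
Uniformly for bounded $(\tau_-,j)$,
\begin{equation}\label{unif}
\int\bar\tau'\varpi\,d\mu\le C,\qquad \varpi(0)\ge c .
\end{equation}
\end{prop}

\begin{proof}
$\bar E$ is convex because $\bar n\bar\tau$ decreases. Since $\Lambda$ is nondecreasing and concave,
\[
\bar E^2\Lambda_\tau\le2(1-\bar n\tau)\int_{\tau_-}^\tau\Lambda\Lambda_\tau\le(1-\bar n\tau)\Lambda^2 .
\]
This says that $\bar E/\Lambda$ is nondecreasing. Hence $0\le F'\le j^2\bar E'/\Lambda$. The function $\bar E^2$ has a nondegenerate double zero at $\tau_-$, which gives the behavior at $-\infty$. At $+\infty$, $\bar\tau$ is comparable to $\mu^2$, so $\bar n$ and $\bar N$ decay faster than any power and $G=O(\mu^{-2\gamma-1})$.

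As $(\bar n-\bar E^2/2)'=-\bar E$, we have
\[
\varpi=\bar n-\tfrac12(\bar E^2-\mu_+^2)+p(\bar\tau)\le\bar n+p(\bar\tau).
\]
This gives \eqref{first}, and also $\int\bar\tau'\varpi\,d\mu\le\int(\bar n+p)\,d\tau\le C$. By \eqref{prof}, there is a uniform $c_0\in(0,1)$ such that $\bar E\ge1$ wherever $\bar n\le c_0$. Thus $\bar n\ge c_0$ at $\bar N=c_0$, and
$\varpi(0)\ge\int\bar\mu_+\,d\bar N\ge c_0-c_0^2/2$.
\end{proof}

\subsection{A variational inequality for the profile}
We call \emph{layer} a continuous function $n(N)$ on $[0,\infty)$ such that $n(0)=0$, $n>0$ on $(0,\infty)$, $n-N^2/2$ is concave and $n'\ge-\sqrt{2n}$. We write $y=n'-N$, which is nonincreasing. The profile $\bar n$, as a function of $\bar N$, is a layer with $y=\bar\mu$. For a continuous weight $a\ge0$, set
\begin{gather*}
B_a(y|z)=\int_z^y(y-z')a(z')\,dz'\ge0,\qquad \A_a[n]=\int\big(B_a(y|-N)+a(-N)n\big)dN,\\
\B[n]=\liminf_{\theta\to0}\Big(\ln n(\theta)+\int_\theta^\infty\frac{y_+}n\,dN\Big).
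\end{gather*}
If $W''=a$, then $B_a(y|z)=W(y)-W(z)-W'(z)(y-z)$, and therefore
\begin{equation}\label{Aid}
B_a(y|-N)+a(-N)n=W(y)-W(-N)-\big(W'(-N)n\big)' .
\end{equation}

\begin{prop}\label{var}
Let $j>\cs(\tau_-)$ and $a=\bar\tau'$. Let $n$ be a layer for which $\A_a[n]$ and $\int g(y)/n\,dN$ are finite. Then
\[
\A_a[n]+\int_0^\infty\frac{g(y)}n\,dN+\B[n]\ \ge\ \int_\R\bar\tau'\big(\varpi-p(\bar\tau)\big)d\mu-\ln\tau_-+\int_0^\infty B_a(y|\bar\mu)\,dN .
\]
\end{prop}

\begin{proof}
Regard $\bar n$, $\bar\mu$ and $\hat\tau=\bar\tau(\bar\mu)$ as functions of $N$. Let $W'=\bar\tau$ and $r=n-\bar n$, so that $r'=y-\bar\mu$. By Fubini's theorem,
\[
\A_a[\bar n]=\int\bar\tau'(\mu)\Big(\int_\mu^\infty g\Big)d\mu=\int\bar\tau'\big(\varpi-p(\bar\tau)\big)d\mu<\infty .
\]
Let $0<\theta<Z$ with $\bar\mu(\theta)\ge0$, and let $\A^Z$ be the part of $\A_a$ over $(0,Z)$. By \eqref{Aid},
\[
\A^Z[n]-\A^Z[\bar n]=\int_0^Z\big(W(y)-W(\bar\mu)\big)dN-\bar\tau(-Z)r(Z).
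\]
On $(\theta,Z)$ the integrand is $\hat\tau r'+B_a(y|\bar\mu)$. On $(0,\theta)$ it is at least
\[
\hat\tau(\theta)r'-B_a(\bar\mu|\bar\mu(\theta))\ge\hat\tau(\theta)r'-B_a(\bar\mu|-N).
\]
So the integral over $(0,\theta)$ is at least $\hat\tau(\theta)r(\theta)-o(1)$ as $\theta\to0$.

By convexity, $\bar E(y)\ge\bar E(\bar\mu)+(1-\bar n\hat\tau)r'=n'-\bar n\hat\tau r'$. Hence
\[
\ln n(\theta)+\int_\theta^Z\frac{\bar E(y)}n\ge\ln n(Z)-\int_\theta^Z\frac{\hat\tau\bar nr'}n .
\]
The two terms linear in $r'$ add up to $\hat\tau rr'/n$. The function $\Gamma=r-\bar n\ln(n/\bar n)$ is nonnegative, and
\[
\Gamma'=\frac{rr'}n+\bar n'\Big(1-\frac{\bar n}n-\ln\frac n{\bar n}\Big)\le\frac{rr'}n .
\]
Since $\hat\tau$ decreases, $\int_\theta^Z\hat\tau rr'/n\ge[\hat\tau\Gamma]_\theta^Z$. Altogether,
\begin{multline*}
\A^Z[n]-\A^Z[\bar n]+\ln n(\theta)+\int_\theta^Z\frac{\bar E(y)}n\ \ge\ \int_\theta^ZB_a(y|\bar\mu)+\Big(\hat\tau\bar n\ln\frac n{\bar n}\Big)(\theta)-o(1)\\
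+\Big(\big(\hat\tau-\bar\tau(-N)\big)r+\bar E'(\bar\mu)\ln\frac n{\bar n}+\ln\bar n\Big)(Z).
\end{multline*}

As $Z\to\infty$, $\ln\bar n\to-\ln\tau_-$ and $0\le\hat\tau-\bar\tau(-Z)\to0$, while $r\ge-1$. Next, $\ln(n/\bar n)\ge-\mathbf 1_{n\le1}/n$. If $N$ is large and $n\le1$, then $-N-2\le y\le0$. There $g(y)=\bar E(y)\ge c\bar E'(\bar\mu)$ by Proposition \ref{profile}. So $\bar E'(\bar\mu)\mathbf 1_{n\le1}/n$ is integrable at infinity, and tends to zero along a sequence of values $Z$.

Finally, $y(0+)=\infty$, since otherwise $\int g(y)/n$ would diverge at $0$. Thus $n(\theta)\ge\theta$ for small $\theta$. By the Cauchy--Schwarz inequality,
\[
\Big(\hat\tau\bar n\ln\frac n{\bar n}\Big)(\theta)\ge-\frac{\hat\tau(\theta)\bar n(\theta)^2}\theta\ge-\int_0^\theta\hat\tau\bar E^2dN\to0 .
\]
Let $Z\to\infty$ and then $\theta\to0$, and recall that $\bar E(y)=g(y)+y_+$.
\end{proof}

\subsection{Existence, modulated energy and a priori assumption}
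We drop the index $\e$. Put
\[
n=e^{-\phi},\quad M=\int_0^x\rho,\quad k=\int_0^xn,\quad N=\frac{k_w-k}\e,\quad y=\frac{M-k_w}\e .
\]
The subscript $w$ denotes the value at $x=\ell$, so $n_w=\exp(-V/\delta^2)$. We have $\e^2\phi_x=M-k$. At a fixed time, regard $n$ and $y$ as functions of $N\in[0,N_*]$, where $N_*=k_w/\e$. Then $y$ is nonincreasing, and
\[
n'=\e\phi_x=y+N,\qquad n'(N_*)=0,\qquad |dx|=\e\,dN/n .
\]
We define $\A_a[n]$ by integrating over $(0,N_*)$, and set
\[
\B=\ln n_w+\int_0^{N_*}\frac{y_+}n\,dN,\qquad D=\frac1\e\big|\{x:-3\le y\le1\}\big| .
\]
Integrals in $dm=\rho\,dx$ are over $0<m<M_w$ unless limits are shown.

\begin{prop}\label{poisson}
We have $n'\ge-\sqrt{2n}$, $k_w\le M_w+2\e$, $n+|\phi_x|\le C\e^{-2}$ and $\B\le C|\ln\e|$. If $N_*>3$, then
\begin{equation}\label{Blow}
\B\ge-1-2\ln(1+D).
\end{equation}
If $k_w\le M_w$, and $\omega(m)\ge0$ is $C^1$ and nondecreasing, then
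\begin{equation}\label{work}
\int\omega\Big(\phi_x-\frac{y_+}\e\Big)dm\ge\A_a[n]-\omega(k_w)n_w,\qquad a(z)=\e\omega'(k_w+\e z).
\end{equation}
\end{prop}

\begin{proof}
Where $n'<0$, we have $(n-n'^2/2)'=-n'y'\le0$. At the next zero of $n'$, the quantity $n-n'^2/2$ is positive. Hence $n'\ge-\sqrt{2n}$. At $N=0$ this bounds $k_w$. The bounds on $\phi_x$ and $n$ follow. If $N_0$ is the right end of $\{y>0\}$, or $0$ when that set is empty, then $\B\le\ln n(N_0)$.

For \eqref{Blow}, use $\xi=(\ell-x)/\e$, so that $N_\xi=n$ and $(\ln n)_\xi=y+N$. Let $\{y>1\}=[0,\xi_1)$. As long as $\int_0^\xi N\le1$, we have $n\le e^{\B+1-(\xi_1-\xi)_+}$. Suppose $e^{\B+1}(1+D)^2<1$. Integrating twice, we find that $n$, $N$ and $\int_0^\xi N$ stay below $1$ up to $\xi_1+D$. There $y=-3$, so $n'<-2<-\sqrt{2n}$. This is impossible.

Finally, let $W'(z)=\omega(k_w+\e z)$. The left side of \eqref{work} equals $\int W'(y)(N-y_-)\,dy$. Integration by parts turns it into $\int_0^{N_*}(W(y)-W(-N))\,dN$. Now use \eqref{Aid}.
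\end{proof}

Solutions in case (c) exist on every interval $[0,T]$, for every bounded, compactly supported $f(0)\ge0$. We use the following linear result \cite{Bar,Boy}, after reflection across $x=0$. For a bounded field that is Lipschitz in $x$, the Vlasov equation with absorbing walls has a unique bounded weak solution. This solution is constant along characteristics and has a bounded trace.

Now consider the functions $M$ with $M(t,0)=0$, $M\le\int\rho(0)$, $0\le M_x\le C_\e$ and $|M_t|\le C_\e$. They form a compact convex subset of $C([0,T]\times[0,\ell])$. Each gives a field bounded by $C\e^{-2}$, independently of $C_\e$. The linear solution therefore has a fixed velocity support, and its mass function lies in the same set if $C_\e$ is large. This map is continuous by uniqueness for the linear problem and for the Poisson equation. Schauder's theorem gives a solution.

We return to an admissible solution. Define the \emph{edge label} $\sigma(t)<M_w$ by
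\begin{equation}\label{sigma}
\int_0^\ell(M-\sigma)_+dx=\delta V ,
\end{equation}
and put
\[
I=-\sigma',\qquad L=|\{M>\sigma\}|,\qquad \mu=\frac{m-\sigma}\e,\qquad q=\frac{\sigma-k_w}\e .
\]
Under integrals in $x$, functions of $m$ are evaluated at $m=M(t,x)$. Thus $y=\mu+q$. The function $\sigma$ is Lipschitz and $L$ is lower semicontinuous. Since $M_t=-J$, differentiating \eqref{sigma} gives a form of the Shockley--Ramo formula,
\begin{equation}\label{ramo}
IL=\int_\sigma^{M_w}u\,dm+\delta V' .
\end{equation}

Let $F^c=\mu_++(5-|\mu|)_+^2/20$. A \emph{reference} consists of the following objects, with bounds independent of $\e$.
\begin{itemize}
\item Finitely many functions $F_i$, each equal to $F^c$ or to the function $F$ of a profile with $j_i>\cs(\tau_i)$. We put $G_i=F_i-\mu_+$, $\varpi_i=\int_\mu^\infty G_i$ and $\Pi_i=\varpi_i(-\infty)$.
\item Lipschitz weights $\chi_i(t)\ge0$ with sum $1$. From now on $G=\sum\chi_iG_i$.
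\item Smooth functions $u^o,P^o$ of $(t,m)$ such that $u^o_t+P^o_m=0$, $u^o_m\ge0$, $u^o(t,0)=0$ and $P^o(t,\sigma)=\sum\chi_i\Pi_i$.
\end{itemize}
We associate with it
\begin{gather*}
u^s(t,m)=\frac1\e\int_0^t\sum\chi_i(t')F_i(\mu(t',m))\,dt',\qquad \bar u=u^o+u^s-u^s(t,0),\\
\pi(t,m)=\sum\chi_i\varpi_i(\mu)+\big(P^o(t,m)-P^o(t,\sigma)\big)\mathbf 1_{m\le\sigma}.
\end{gather*}
Then $\bar u_m\ge0$. The modulated energy is
\begin{gather*}
\HH=K+\int\Big(n\ln n-n+\tfrac12(\e\phi_x-\mu_+)^2+\mu_+N+\pi\Big)dx,\\
K=\mathcal E-\int u\bar u\,dm+\tfrac12\int\bar u^2dm\ \ge\ \int\big(\tfrac12(u-\bar u)^2+\ie\big)dm .
\end{gather*}

\begin{prop}\label{basic}
$\HH$ is absolutely continuous. With $\bar f=\mu_+/\e-\pi_m$,
\begin{multline*}
\HH'\le-\int\bar u(\phi_x-\bar f)\,dm+\int\pi_t\,dx-\int\bar u_m\Big(p-\frac{\nu\e^2}4\bar u_m\rho\Big)dm\\
+\int(u-\bar u)(\bar f-\bar u_t)\,dm-\e^{-1/3}V'q .
\end{multline*}
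\end{prop}

\begin{proof}
The function $\psi=\bar u(t,M)$ is continuous, with $\psi_x\in L^\infty$ and $\psi_t\in L^2$. By mollification it can be used in the momentum equation. With $\bar u_w=\bar u(t,M_w)$, we get
\begin{multline*}
K'=\int(u-\bar u)(\phi_x-\bar u_t)\,dm-\int\big(\bar u_m(\rho P-J^2)+\mathfrak d\big)dx\\
-\big(\Theta_w-\bar u_wP_w+\tfrac12\bar u_w^2J_w\big).
\end{multline*}
By \eqref{signs}, the last bracket is nonnegative, and the second integral is at least $\int\bar u_m(p-\nu\e^2\bar u_m\rho/4)\,dm$.

The function $k$ minimizes the convex functional
\begin{equation}\label{W}
\int\Big(k_x\ln k_x-k_x+\frac{(M-k)^2}{2\e^2}\Big)dx+\frac V{\delta^2}k(\ell),\qquad k(0)=0,\quad k_x\ge0,
\end{equation}
because it solves the Euler--Lagrange equation. Let $\mathcal W(t)$ be the minimum. Comparing with the minimizers at nearby times gives $\mathcal W'=-\int J\phi_x\,dx+\delta^{-2}V'k_w$. By \eqref{sigma}, $\int\mu_+dx=\e\delta^{-2}V$, and hence
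\[
\HH=K+\mathcal W+\int\big(\pi-\tfrac12\mu_+^2\big)dx-\delta^{-2}V\sigma .
\]
The last two terms have derivative $\int(\bar fJ+\pi_t)\,dx-\delta^{-2}V'\sigma$, since the terms $\pm\delta^{-2}VI$ cancel. Adding gives the result.
\end{proof}

The \emph{crude reference} has the single function $F^c$, with $u^o=0$ and $P^o$ constant. We mark its quantities with a superscript $c$. Fix $\beta>0$ such that $L^0>2\beta$ and $\sigma^0-\cs(1)(T-t)>2\beta$ on $[0,T]$. Our a priori assumption is
\begin{equation}\label{apriori}
L>\beta,\qquad |\sigma-\sigma^0|<\beta,\qquad K^c<\e^{-1/6}.
\end{equation}
At $t=0$ we have $L\ge\ell-A$ and $M_w-\sigma\le C\delta$. So \eqref{apriori} holds initially for small $\e$. It is an open condition in $t$. Let $T_\e$ be the first time at which it fails, or $T$ if it never does. The estimates below hold on $[0,T_\e]$.

\subsection{Estimates in the sheath}
The distance from the label $m$ to the wall is $d(t,m)=|\{M>m\}|$. Differentiating $\int\Psi(M)\,dx=\int\Psi'(m)\,d\,dm$, for smooth $\Psi$ with $\Psi(0)=0$, gives $d_t=-u\mathbf 1_{m<M_w}$. Introduce
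\[
s=\frac t\delta,\qquad z=\frac{M_w(0)-m}\delta ,
\]
and let $Q(s)$ and $Z(s)$ be the values of $z$ at $m=\sigma$ and $m=M_w$. Then $Q'=I$, $Z$ is nondecreasing, and $d$ is nondecreasing in $z$. With $w=\delta u^c$ and $r=\delta(u^c-u)\mathbf 1_{z>Z}$, we have
\begin{equation}\label{diode}
\begin{gathered}
d_s=-w\mathbf 1_{z>Z}+r,\qquad \int_Z^Qd\,dz=V,\qquad LQ'=\int_Z^Q(w-r)\,dz+\delta V',\\
w(s,z)=\int_0^s\e^{1/3}F^c\big(\e^{-1/3}(Q(s')-z)\big)\,ds' .
\end{gathered}
\end{equation}
The last integrand lies between $(Q-z)_+$ and $(Q-z)_++2\e^{1/3}$, and vanishes if $z\ge Q+5\e^{1/3}$. By \eqref{apriori}, $\|r(s)\|_{L^2(dz)}\le2\e^{1/4}$.

\begin{prop}\label{bounds}
For small $\e$,
\begin{equation}\label{Ibd}
c\delta\le M_w-\sigma\le C\delta,\qquad c\min(t/\delta,1)-C\e^{1/4}\le I\le C .
\end{equation}
\end{prop}

\begin{proof}
Let $S=Q-Z$ and $\theta=\min_{[0,T]}V/(2\ell)$. Since $d\le\ell$, we have $S\ge2\theta$. Work on an initial interval where $S\le S_*$, with $S_*$ a large constant. As $w\ge0$, we have $Q'\ge-o(1)$ there.

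Let $s_1=4\sqrt{\ell/\theta}$. We claim that $Z(s+s_1)\ge Q(s)-\theta$. If not, the labels in $(Q(s)-\theta,Q(s)-\theta/2)$ survive until $s+s_1$, with $w(s',z)\ge\theta(s'-s)/4$. Their mean distance to the wall then drops by $2\ell-o(1)$, which is impossible. It follows that $Q(s+s_1)\ge Q(s)+\theta$. Consequently,
\begin{equation}\label{age}
z>Z(s)\quad\text{implies}\quad Q(s')<z-\theta\ \text{ for all }s'\le s-3s_1 .
\end{equation}

Next let $b=\sqrt{\beta/(S_*+1)}$, $s_0\le s\le s_0+b$ and $z>Q(s_0)+1$. By \eqref{age} and $Q'\ge-o(1)$, we have $w(s_0,z)=0$. Also $d(s_0,z)>\beta$. While this label survives, $w_s\le S_*+1$. Thus $d(s,z)\ge\beta/2-\int_{s_0}^s|r|$. Since $\int_Z^Qd\,dz=V$, we get $Q(s)-Q(s_0)\le C$, with $C$ independent of $S_*$. Therefore
\[
S(s)\le C+Q(s)-Q((s-s_1)_+)\le C\sqrt{S_*+1}.
\]
For large $S_*$ this improves $S\le S_*$. So $S\le C$ throughout.

Now \eqref{age} gives $w\le C$ for $z>Z$, and hence $Q'\le C$. This in turn gives $w\ge c\min(s,1)$ on $(Z,Z+\theta)$. The lower bound for $Q'$ follows from \eqref{diode}.
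\end{proof}

In particular, $\int I_-\,dt\le C\e^{7/6}$. Also $\sigma(t')-\sigma(t)\ge c(t-t')$ whenever $t\ge\max(t',\delta)$. For $m\le M_w(t)$ and $t'\le t$, we have $\e\mu(t',m)\le C\delta-c(t-t')$. Inserting these bounds into the definition of $u^s$, we obtain for every reference
\begin{gather}
u^s\le C\delta^{-1},\qquad u^s_m\le C\delta^{-2},\qquad |u^s-u^c|\le C\delta/\e\qquad(m\le M_w),\label{us1}\\
u^s(t,\sigma+\e\mu)\le
\begin{cases}C\int_{-\infty}^\mu\sum F_i,&t\ge\delta,\\ C(\delta/\e)\sum F_i(\mu+1),&t\le\delta.\end{cases}\label{us2}
\end{gather}
Note that $\delta^2/\e=\e^{1/3}$. By \eqref{ramo}, \eqref{apriori} and \eqref{us1},
\begin{equation}\label{ramo2}
\int_\sigma^{M_w}|u-u^s|\,dm=o(1),\qquad \int_\sigma^{M_w}u^s\,dm=IL+o(1).
\end{equation}

\subsection{Energy estimates}
We first bound $q$. By \eqref{sigma},
\[
\e\B=\int\big((\mu+q)_+-\mu_+\big)dx=q\tilde L,\qquad \tilde L:=\int_0^1|\{\mu>-\theta q\}|\,d\theta .
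\]
If $q>0$, then $\tilde L\ge L\ge c$, by \eqref{sigma} and \eqref{Ibd}. So $q\le C\e|\ln\e|$. In all cases $N_*>3$, and \eqref{Blow} with $D\le\ell/\e$ gives $|\B|\le C|\ln\e|$. Again by \eqref{sigma} and \eqref{Ibd}, $|\{\mu>1\}|\ge c$. Thus $c\min(|q|,1)\le\e|\B|$, and
\begin{equation}\label{q}
|q|\le C\e|\ln\e|,\qquad \tilde L\ge c,\qquad |\tilde L-L|\le\e D .
\end{equation}

For a reference, let $a(z)=\e u^s_m(t,k_w+\e z)$ and $\hat I=\tilde L^{-1}\int_\sigma^{M_w}u^sdm$. Then $0\le\hat I\le C$. Set
\begin{align*}
\G_+&=\A_a[n]+\frac I\e\int G(\mu)\,dx+(1-\sqrt\delta)\int u^s_mp\,dm,\qquad \G=\G_++\hat I\B,\\
\mathcal K&=\sum\chi_i'\int\big(\varpi_i(\mu)-\Pi_i\mathbf 1_{\mu\le0}\big)dx,\\
\mathcal O&=\int_0^\sigma u^o_m\big(P^o-(1-\sqrt\delta)p\big)dm-\int_0^{k_w}u^o_m(t,k)\,n\,dk+\int_{M\le\sigma}P^o_t\,dx .
\end{align*}

\begin{prop}\label{master}
For every reference, uniformly in time,
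\begin{equation}\label{mast}
\HH'\le-\G+\int_\R u^s(t,\sigma+\e\mu)\,G\,d\mu+\mathcal K+\mathcal O+o(1).
\end{equation}
For $t\le\delta$, $\HH(t)\le\HH(0)+o(1)$. For $t\ge\delta$, $\G_+\ge0$ and $\HH'\le C-\G_+/2$.
\end{prop}

\begin{proof}
We go through the terms in Proposition \ref{basic}. The constant $u^s(t,0)$ is exponentially small by \eqref{us2}, and so is its time derivative. It may be ignored. We have $\bar f=(\mu_++G)/\e-P^o_m\mathbf 1_{m\le\sigma}$, so that $\bar f-\bar u_t=P^o_m\mathbf 1_{m>\sigma}$. The last two terms in Proposition \ref{basic} are $o(1)$ by \eqref{ramo2} and \eqref{q}.

If $\nu>0$, then \eqref{us1} and Young's inequality give
\[
\nu\e^2\bar u_m\rho\le C\delta\rho\le\sqrt\delta\,p+C\delta^{1+\frac1{2(\gamma-1)}} .
\]
Since $\int\bar u_m\,dm\le C/\delta$, the last summand contributes $o(1)$. Next,
\[
\int\pi_t\,dx=\mathcal K-\frac I\e\int G\,dx+\int_{M\le\sigma}P^o_t\,dx .
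\]

By convexity, $y_+-\mu_+\ge q\mathbf 1_{\mu>0}$. As $q/\e=\B/\tilde L$, inequality \eqref{work} yields
\begin{align*}
\int u^s\Big(\phi_x-\frac{\mu_+}\e\Big)dm&\ge\A_a[n]+\hat I\B-o(1),\\
\int u^o\Big(\phi_x-\frac{\mu_+}\e\Big)dm&\ge\int_0^{k_w}u^o_m(t,k)\,n\,dk-o(1).
\end{align*}
In the second line we used $\delta|\B|\to0$. Finally, $\int_0^\sigma u^sP^o_m\,dm=O(\delta)$ by \eqref{us2}. Since $\int G\,d\mu=P^o(t,\sigma)$,
\[
\frac1\e\int u^oG\,dm-\int_0^\sigma u^oP^o_m\,dm=\int_0^\sigma u^o_mP^o\,dm+o(1).
\]
This proves \eqref{mast}.

Clearly $|\mathcal K|\le C$ and $\mathcal O\le C$. For $t\le\delta$, the right side of \eqref{mast} is at most $C(|\ln\e|+\delta/\e+I_-/\e)$. Its integral over $(0,\delta)$ tends to zero. For $t\ge\delta$, we have $\int u^sG\,d\mu\le C$ by \eqref{us2}, and $\G_+\ge cD$. Then \eqref{Blow} gives $\G\ge\G_+/2-C$.
\end{proof}

\begin{prop}\label{crude}
Uniformly on $[0,T_\e]$,
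\begin{equation}\label{cr}
K^c+\int\big(n\ln n+(\e\phi_x-\mu_+)^2\big)dx\le C,\qquad \|M-k\|_{L^\infty}\to0 .
\end{equation}
For every large $R$ and all sufficiently small $\e$,
\begin{equation}\label{tight}
\int_{\delta<t<T_\e}\int(y-R)_+\,dN\,dt\le CR^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Use $k=\min(M,\sigma)$ as a competitor in \eqref{W} at $t=0$. By \eqref{data}, every reference with $u^o(0,\cdot)=0$ satisfies
\begin{equation}\label{H0}
\HH(0)\le A\,\ie(1)-A+\int\pi(0,M)\,dx+o(1).
\end{equation}
Proposition \ref{master} then bounds $\HH^c$ and $\int_{\delta<t<T_\e}\G^c_+\,dt$. This gives the first part of \eqref{cr}.

It follows that $M-k=O(\delta)$ in $L^2$, and that the functions $k$ are equicontinuous in $x$. Moreover $M$ is monotone, and $M-k\to0$ at both endpoints. So the convergence is uniform.

For $R>0$,
\begin{equation}\label{super}
B_a(y|-N)\ge(y-R)_+\int_0^Ra .
\end{equation}
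For the crude reference and $t\ge\delta$, the bounds $I\le C$ and \eqref{us2} give $\int_0^Ra\ge cR^2-C$. This proves \eqref{tight}.
\end{proof}

\subsection{Convergence of the current}
For $t>T_\e$, redefine $I=1$ and $L=\beta$, and continue $\sigma$ accordingly. Along a sequence $\e\to0$, we may assume that $T_\e\to T^*$ and $\sigma\to\sigma^*$ locally uniformly. Then $\sigma^*(0)=A$ and $c\le I^*:=-(\sigma^*)'\le C$.

\begin{prop}\label{liouville}
Let $L,V>0$ be constants. Let $Q:\R\to\R$ be Lipschitz with $c\le Q'\le C$, and set $Y(s,z)=\int_0^\infty b\,(Q(s-b)-z)_+db$. Suppose that
\[
\int_{z<Q(s)}(L-Y(s,z))_+dz=V\qquad\text{for all }s\in\R .
\]
Then $Q'\equiv\frac{4\sqrt2}9V^{3/2}L^{-2}$.
\end{prop}

\begin{proof}
Define $Z(s)$ by $Y(s,Z)=L$. Then $c\le Q-Z\le C$. Differentiating the constraint gives
\[
Q'(s)=\int_0^\infty\kappa(s,b)\,Q'(s-b)\,db,\qquad \kappa(s,b)=\frac bL\big(Q(s-b)-Z(s)\big)_+ .
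\]
The kernel has integral $Y(s,Z)/L=1$. It is bounded, it vanishes for $b\ge b_1$, and it is at least $\kappa_0(b)=cb\,\mathbf 1_{(0,b_0)}$, for some constants $b_0,b_1>0$. By the maximum principle, the oscillation of $Q'$ on $[s,\infty)$ equals its oscillation on $[s,s+b_1]$.

We now use Doeblin's argument. A high convolution power of $\kappa_0$ is bounded below on $[1,b_1+2]$. Hence every nonnegative solution $v$ of the same integral equation satisfies $v\ge c\int_{s-2}^{s-1}v$ on $[s,s+b_1]$. Apply this to $Q'-\inf Q'$ and to $\sup Q'-Q'$. The oscillation of $Q'$ on $[s,s+b_1]$ is then at most $1-c$ times its oscillation on $\R$. Letting $s\to-\infty$ shows that $Q'$ is a constant $j$.

It follows that $Y=jb^3/6$ at $z=Q(s)-jb$. So $V=\frac34jL(6L/j)^{1/3}$, which is the stated value.
\end{proof}

\begin{prop}\label{current}
Along a subsequence, $L\to L^*$ and $I\to I^*$ in $L^1(0,T^*)$, with
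$I^*=\frac{4\sqrt2}9V^{3/2}(L^*)^{-2}$. Moreover,
\[
\delta^2\phi\to V\big((x-\ell+L^*)_+/L^*\big)^{4/3}\qquad\text{in }L^1(0,T^*;L^\infty(0,\ell)).
\]
\end{prop}

\begin{proof}
\emph{Compactness of $L$.} Almost everywhere on $\{M=\sigma\}$ we have $\rho=0$, hence $J=0$, hence $I=0$. So $|\{M=\sigma\}|=0$ for a.e.\ $t\ge\delta$. At such times $d$ is continuous at $(t,\sigma(t))$, and we may integrate $d_t=-u$ up to this point. By \eqref{us2} and \eqref{cr}, $\int_0^\sigma u^2dm\le C$ for $t\ge\delta$. Thus, for $\delta\le t_1<t_1+h\le T_\e$,
\begin{equation}\label{trace}
\int_{t_1}^{t_1+h}|L(t)-d(t_1,\sigma(t))|\,dt\le C\int_{t_1}^{t_1+h}\int_{\sigma(t_1+h)}^{\sigma(t)}|u|\,dm\,dt\le Ch^{3/2}.
\end{equation}
The function $t\mapsto d(t_1,\sigma(t))$ is bounded and monotone. So $L$ is within $C\sqrt h$ in $L^1$ of a function with at most $T/h+1$ monotone pieces. By Helly's theorem, $L\to L^*\ge\beta$ in $L^1$ along a subsequence.

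\emph{Blow-up.} By continuity of translations and Fubini's theorem, along a further subsequence, $L(t_0+\delta\,\cdot)\to L^*(t_0)$ in $L^1_{loc}(\R)$ for a.e.\ $t_0\in(0,T^*)$. Fix such a $t_0$. Translate $s$ and $z$ so that $t_0$ corresponds to $s=0$ and $Q(0)=0$.

Along any subsequence, a further one has $Q\to Q_\infty$ locally uniformly, with $c\le Q_\infty'\le C$. Let $Y$ be associated with $Q_\infty$ as in Proposition \ref{liouville}. Then $w\to Y_s$ locally uniformly. By \eqref{trace} with $h=O(\delta)$, we have $d(s_0,\cdot)\to L^*(t_0)$ in $L^1_{loc}(Q_\infty(s_0),\infty)$ for every $s_0$. From \eqref{diode},
\[
\Big|d(s,z)-\Big(d(s_0,z)-\int_{s_0}^sw\Big)_+\Big|\le\int_{s_0}^s|r| .
\]
Taking $s_0$ very negative, we obtain $d(s,\cdot)\to(L^*(t_0)-Y(s,\cdot))_+$ in $L^1_{loc}$ for every $s$. The constraint in \eqref{diode} passes to the limit. By Proposition \ref{liouville}, $Q_\infty=js$, where $j$ is the Child--Langmuir current for $L^*(t_0)$ and $V(t_0)$. The limit is unique, so no further extraction was needed.

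Furthermore, $w\mathbf 1_{z>Z}=r-d_s$ converges weakly to $Y_s\mathbf 1_{Y<L^*(t_0)}$. Since $Y_s>0$ for $z<js$, the indicator functions converge weakly there to an indicator function. Hence they converge in $L^1_{loc}$. By \eqref{diode}, $Q'\to j$ in $L^1_{loc}$.

By \eqref{cr}, for each $s$ and uniformly in $x$,
\begin{align*}
\delta^2\phi&=V-\e^{1/3}\int_x^\ell\mu_+\,dx+o(1)=\int_{z<Q}(d-\ell+x)_+dz+o(1)\\
&\to j\int_0^\infty\Big(x-\ell+L^*-\frac{jb^3}6\Big)_+db=V\Big(\frac{(x-\ell+L^*)_+}{L^*}\Big)^{4/3},
\end{align*}
with $V$ and $L^*$ taken at $t_0$. Integrate these limits over $0<s<1$ and over $t_0$. Dominated convergence and continuity of translations complete the proof.
\end{proof}

After one more extraction, for a.e.\ $t\in(0,T^*)$,
\begin{equation}\label{good}
I(t)\to I^*(t),\qquad I(t-\e\,\cdot)\to I^*(t)\quad\text{in }L^1_{loc}(\R).
\end{equation}

\subsection{The sharp energy estimate}
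Let $\tau^*$ be the simple wave \eqref{wave} built from $\sigma^*$, and let $\tau^*_s$ be its trace. By \eqref{apriori}, $\tau^*=1$ for $m\le0$, up to a time slightly larger than $T^*$.

For $h>0$, let $\tau^h(t,m)=\tau^*(t,m-h)$, extended by $1$ for $t\le0$. It is Lipschitz in a neighborhood of $\{m\le\sigma^*+h/2\}$. Let $u^o,n^o,p^o$ be the mollifications in $(t,m)$ of $U(\tau^h)$, $1/\tau^h$, $p(\tau^h)$ at a scale $h'\ll h$, and let $P^o=n^o+p^o$. Then
\[
u^o_t+P^o_m=0,\qquad u^o_m\ge0,\qquad n^o_t,\,p^o_t,\,P^o_m\le0,\qquad u^o(t,0)=u^o(0,m)=0 .
\]

Let $\tilde I$ be a smooth approximation of $I^*$ with the same bounds, and let $\eta>0$ be small. Define $\tau^o(t)$ and $j(t)$ by
\[
\Pi(\tau^o)=P^o(t,\sigma),\qquad j=\max\{\tilde I,\cs(\tau^o)\}+C_1\eta .
\]
Take a square grid of mesh $\eta$ in the $(\Pi,j)$-plane that contains the line $\Pi=\Pi(1)$. Denote its nodes by $(\Pi(\tau_i),j_i)$. Let $\chi_i(t)$ be the bilinear interpolation weights of the point $(\Pi(\tau^o),j)$.

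For a large fixed $C_1$, every node with $\chi_i(t)>0$ satisfies $\tau_i\ge1$, $j_i>\cs(\tau_i)$ and $j_i\ge\tilde I(t)$. With the corresponding profiles, we obtain a reference. As $\e\to0$, the weights converge uniformly to weights $\chi^*_i$. In this subsection, constants written $c,C$ do not depend on $\eta,h,h',\tilde I$. Set
\[
\Delta(t)=c\sum\chi_i\int_0^{N_*}\min\big\{1,B_{\bar\tau_i'}(y|\bar\mu_i)\big\}e^{-N}dN .
\]

\begin{prop}\label{layer}
For a.e.\ $t\in(0,T^*)$,
\begin{multline*}
\limsup_{\e\to0}\Big(-\G+\int u^sG\,d\mu+\mathcal K+\Delta\Big)\\
\le\sum\chi^*_i\big(-I^*\en(\tau_i)+C|j_i-I^*|\big)+C_\eta(I^*-\tilde I)_+ ,
\end{multline*}
where $C_\eta$ depends only on the grid.
\end{prop}

\begin{proof}
Fix $t$ satisfying \eqref{good}. By \eqref{Ibd}, Proposition \ref{profile} and dominated convergence,
\[
u^s(t,\sigma+\e\mu)\to\sum\chi^*_i\frac{j_i^2}{I^*}\big(\bar\tau_i(\mu)-\tau_i\big)\qquad\text{in }C^1_{loc}(\R).
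\]
Let $\Pi^*=\sum\chi_i^*\Pi_i$ and $\varpi^*=\sum\chi^*_i\varpi_i$. By \eqref{us2} and \eqref{first},
\begin{equation}\label{refc}
I^*\lim\int u^sG\,d\mu=\tfrac12(\Pi^*)^2+\int_0^\infty\mu\varpi^*d\mu\le\sum\chi^*_ij_i^2\int\bar\tau_i'\varpi_i\,d\mu .
\end{equation}
The inequality follows by convexity, since it is an equality for a single profile.

We may restrict attention to subsequences along which $\G$ is bounded above. Then $\G_+$ is bounded, and so is $\e^{-1}|\{|\mu|\le R\}|$ for each $R$. Consequently $\mathcal K\to0$ and $D$ is bounded. By \eqref{ramo2} and \eqref{q}, $\hat I\to I^*$. Hence $\B$ is bounded too.

\emph{The limit layer.} The limit of $a$ has infinite integral on $(0,\infty)$. So \eqref{super} gives
\[
\lim_{R\to\infty}\limsup_{\e\to0}\int(y-R)_+dN=0 .
\]
The function $y$ is monotone, and $n'\ge-\sqrt{2n}$. Thus, along a subsequence, $y\to y_\infty$ a.e.\ and $n\to n_\infty$ locally uniformly on $[0,\infty)$, with $n_\infty(0)=0$ and $n_\infty'=y_\infty+N$.

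If $\chi_i^*>0$, Fatou's lemma shows that $\A_{\bar\tau_i'}[n_\infty]$ and $\int g_i(y_\infty)/n_\infty$ are finite. Since $n_\infty$ is locally Lipschitz on $(0,\infty)$, it cannot vanish there. So $n_\infty$ is a layer.

For small $\theta$,
\[
\B=\ln n(\theta)+\int_\theta^{N_*}\frac{y_+}n+\int_0^\theta\frac{y_--N}n .
\]
The last integrand is at least $-1$ where $y>1$, because $n\ge N$ there. It is positive where $y<-3$. So the last integral is at least $-\theta(1+D)$. Hence $\liminf\B\ge\B[n_\infty]$.

\emph{The lower bound.} Let $\lambda_i=\min(j_i^2/I^*,I^*)\ge c$. Recall that $G_i=g_i-p'(\bar\tau_i)\bar\tau_i'$. We pass to the limit in the coefficients of $\G$, and then lower those belonging to the node $i$ to $\lambda_i\chi^*_i$. For the nonnegative terms this costs nothing. For the remaining terms we use \eqref{Blow}, which gives
\[
\frac1\e\int g_i(\mu)\,dx+\B\ge-C_\eta .
\]
The cost is at most $C_\eta(I^*-\lambda_i)\le C_\eta(I^*-\tilde I)_+$.

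For the ion terms we use $dx\ge\e\tau\,d\mu$, together with the convexity inequality
\[
p(\tau)-p'(\bar\tau_i)\tau\ge p(\bar\tau_i)-p'(\bar\tau_i)\bar\tau_i .
\]
Note that $-\int p'(\bar\tau_i)\bar\tau_i\bar\tau_i'\,d\mu=(\tau p+\ie)(\tau_i)$. For the electron terms we use Fatou's lemma and Proposition \ref{var}. We obtain
\[
\liminf(\G-\Delta)\ge\sum\chi^*_i\lambda_i\Big(\int\bar\tau_i'\varpi_i\,d\mu+\en(\tau_i)\Big)-C_\eta(I^*-\tilde I)_+ .
\]
The result follows from \eqref{refc} and \eqref{unif}.
\end{proof}

\begin{prop}\label{sharp}
Given $\zeta>0$, one can choose $\eta$, then $\tilde I$ and $h$, and then $h'$, so that
\[
\limsup_{\e\to0}\ \sup_{t\le T_\e}\Big(\HH(t)+\int_0^t\Delta-\int_0^{\sigma^*(t)}\en(\tau^*)\,dm\Big)\le\zeta .
\]
We may also require that $(u^o,n^o,p^o)$ be within $\zeta$ of $(U(\tau^*),1/\tau^*,p(\tau^*))$ for $m\le\sigma^*-\zeta$.
\end{prop}

\begin{proof}
At $t=0$ we have $\pi\le\Pi(1)$, and $\pi(0,M)\to0$ for $x>A$. So \eqref{H0} gives $\HH(0)\le A\,\en(1)+o(1)$.

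We turn to $\mathcal O$. Since $n^o_t,p^o_t\le0$ and $M-k\to0$ uniformly,
\[
\int_{M\le\sigma}P^o_t\,dx\le\int_0^{\sigma-o(1)}\frac{n^o_t(t,k)}n\,dk+\int_0^\sigma p^o_t\,\tau\,dm+o(1).
\]
Optimizing pointwise in $n$ and $\tau$, we get $\mathcal O\le\mathcal O^*+o(1)$, where
\[
\mathcal O^*=\int_0^{\sigma^*}\Big(u^o_mP^o-2\sqrt{-u^o_mn^o_t}-\inf_{\tau>0}\big(u^o_mp(\tau)-p^o_t\tau\big)\Big)dm .
\]
As $h'\to0$, the integrand converges boundedly and a.e. Since $U(\tau^h)_m=\tau^h_t$, its limit is
\[
\tau^h_t\Big(-\frac1{\tau^h}+\tau^hp'(\tau^h)\Big)=\partial_t\en(\tau^h).
\]

For a fixed reference, $\HH'$ is bounded above on $t\ge\delta$. We may therefore integrate \eqref{mast}, using Proposition \ref{layer} and Fatou's lemma. As $\e\to0$ and then $h'\to0$, $\tau^o$ tends to $\tau^h(t,\sigma^*)$. Moreover,
\[
\int_0^{\sigma^*}\partial_t\en(\tau^h)\,dm-I^*\en(\tau^h(t,\sigma^*))=\frac d{dt}\int_0^{\sigma^*}\en(\tau^h)\,dm .
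\]
Thus the assertion holds with $\tau^h$ in place of $\tau^*$, up to a term that vanishes with $h'$ and the error
\[
C\eta+C_\eta\|\tilde I-I^*\|_{L^1}+C\int_0^{T^*}\big(\cs(\tau^h(t,\sigma^*))-I^*\big)_+dt .
\]
By Proposition \ref{simple}, the last integral tends to zero with $h$. Also $\tau^h\to\tau^*$ boundedly, and uniformly on $\{m\le\sigma^*-\theta\}$ for each $\theta>0$. This proves the proposition.
\end{proof}

\noindent{\bf Proof of the main theorem.}
Take a small $\zeta$ and the reference of Proposition \ref{sharp}. We bound $\HH$ from below. Let $\Omega=\{M<\sigma^*-\zeta\}$ and $H(n|b)=n\ln(n/b)-n+b$.

On $\Omega$ we have $\pi\ge\Pi(\tau^*)-2\zeta-o(1)$. By \eqref{cr}, $\tau^*(t,M)=\tau^*(t,k)+o(1)$ there. We use
\[
n\ln n-n+\frac1{\tau^*}=H\Big(n\Big|\frac1{\tau^*}\Big)-n\ln\tau^*,\qquad \ie(\tau)+p(\tau^*)\tau\ge(\ie+\tau p)(\tau^*).
\]
Outside $\Omega$, the electron mass is at most $\zeta+o(1)$, and $n\ln n-n\ge n\ln\zeta-\zeta$. Everywhere $\pi\ge0$. On $\{M\le\sigma\}$ we have $\pi\ge c$, by \eqref{unif}. Proposition \ref{sharp} therefore gives
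\begin{multline}\label{final}
\limsup_{\e\to0}\sup_{t\le T_\e}\Big(\int(u-\bar u)^2dm+\int_\Omega H\Big(n\Big|\frac1{\tau^*(t,k)}\Big)dx\\
+|\{\sigma^*-\zeta\le M\le\sigma\}|+\int_0^t\Delta\Big)\le C\zeta|\ln\zeta| .
\end{multline}

By the Csisz\'ar--Kullback inequality, $k_x\tau^*(t,k)-1$ is small in $L^1(\Omega)$. So $x-\int_0^k\tau^*dm$ is uniformly small on $\Omega$. As $\zeta$ is arbitrary,
\[
\sup_{t\le T_\e}\Big|\ell-L(t)-\int_0^{\sigma^*}\tau^*dm\Big|\to0 .
\]
By \eqref{vol} and Proposition \ref{current}, $(L^*,I^*,\tau^*_s)$ solves \eqref{ode} on $[0,T^*]$. By uniqueness it equals $(L^0,I^0,\tau^0_s)$.

Hence, at time $T_\e$, we have $L\ge2\beta-o(1)$, $\sigma-\sigma^0=o(1)$ and $K^c\le C$. So \eqref{apriori} does not fail there, and $T_\e=T$ for small $\e$. The limits do not depend on the subsequence, so the whole family converges.

The same estimate shows that $k$ and $M$ converge uniformly to $\int_0^x\rho^0$. Since $u^s\to0$ on $\Omega$, statement (i) follows from \eqref{final}. Statement (ii) follows from $M_w-\sigma=O(\delta)$ and Proposition \ref{current}.

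It remains to prove (iii). We can choose the reference so that, outside a set of times of arbitrarily small measure, all active nodes are close to $(\tau^0_s,I^0)$. By \eqref{prof}, $\bar\mu$ and $\bar E>0$ are continuous functions of $(N,\tau_-,j)$, up to $j=\cs(\tau_-)$. Since $\bar\tau'\ge\bar E/j^2$ and $0<\bar E'<1$,
\[
B_{\bar\tau'}(y|\bar\mu)\ge c\,\bar E(\bar\mu)\min\{|y-\bar\mu|,\bar E(\bar\mu)\}^2 .
\]
The bound on $\int\Delta$ in \eqref{final} thus gives $y\to\bar\mu(N;\tau^0_s,I^0)$ locally in measure in $(t,N)$.

By monotonicity of $y$ and \eqref{tight}, the function $n=n_w+\int_0^N(y+N)$ converges to $\bar n$ locally uniformly in $N$, in measure in $t$. Since $x-X^\e=\e\int_N^1dN'/n$, the convergence of the potential follows. The point $x=\ell-L$ has $y=q\to0$. Its distance from $X^\e$ is therefore $O(\e)$ outside a small set of times. So $X^\e\to X^0$ in measure, and the theorem is proved. \qed

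\end{document}
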